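\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}

\title[Non-K\"ahler Einstein metrics on aspherical $4$-manifolds]{Non-K\"ahler Einstein metrics of different volumes on aspherical symplectic $4$-manifolds}
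\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct closed aspherical $4$-manifolds with non-zero signature that are both symplectic and Einstein, and that have no finite cover homotopy equivalent to a complex surface. For every $k$, we find such a manifold carrying $k$ metrics with
\[
\Ric=-g
\]
and pairwise different volumes. Thus the smooth structure of a $4$-manifold does not determine its Einstein constant, and a negative Einstein metric in dimension four need not realize the Yamabe invariant. The manifolds are surface bundles over surfaces. The metrics are obtained by superposing K\"ahler--Einstein metrics that induce opposite orientations.
\end{abstract}

\maketitle

\section{Introduction and statement of the main result}

A basic problem in four-dimensional geometry is to decide which closed manifolds admit Einstein metrics, and to what extent these metrics are canonical; see \cite{Bes87, LeB26}. The classical aspherical examples are rigid. On a compact real- or complex-hyperbolic $4$-manifold, the Einstein metric is unique up to scale and diffeomorphism, by Besson, Courtois, and Gallot \cite{BCG95} and by LeBrun \cite{LeB95}. The second result is the equality case of LeBrun's Riemannian Bogomolov--Miyaoka--Yau inequality $\chi\ge3\sigma$. This inequality holds for Einstein $4$-manifolds having an almost-complex structure with non-zero Seiberg--Witten invariant, and so, by Taubes \cite{Tau94}, for symplectic Einstein $4$-manifolds with $b^+>1$.

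Di Cerbo and Golla \cite{DG23} proved that $\chi\ge3|\sigma|$ for geometrically decomposable aspherical $4$-manifolds, and found non-geometric examples with $\chi=3\sigma>0$. They noted that these examples cannot satisfy both of LeBrun's hypotheses, and they proposed a closer study of how asphericity, Einstein metrics, and LeBrun's inequality interact. Two questions come first in such a study.

\begin{question}\label{Qmain}
Let $M$ be a closed smooth $4$-manifold, for instance an aspherical one, that admits an Einstein metric with negative scalar curvature.
\begin{enumerate}
\item If $M$ is symplectic, or if $\sigma(M)\neq0$, is $M$ finitely covered by a complex surface?
\item Do all metrics on $M$ with $\Ric=-g$ have the same volume?
\end{enumerate}
\end{question}

In this paper, we answer both questions in the negative.

\begin{theorem}\label{Tmain}
For every $k\ge1$ there are infinitely many closed, oriented, smooth $4$-manifolds $M$ with the following properties.
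\begin{enumerate}
\item $M$ is a surface bundle over a surface. It is aspherical and symplectic, and $\sigma(M)\ne0$.
\item No finite cover of $M$ is homotopy equivalent to a compact complex surface.
\item $M$ carries Riemannian metrics $g_1,\dots,g_k$ with $\Ric(g_j)=-g_j$ and
\[
\Vol(g_1)>\Vol(g_2)>\dots>\Vol(g_k).
\]
\end{enumerate}
\end{theorem}

A closed symplectic $4$-manifold with an Einstein metric of non-negative scalar curvature is diffeomorphic to a complex surface \cite{LeB09}. Theorem~\ref{Tmain} shows that this fails in the negative case. In particular, LeBrun's inequality applies to manifolds that are not complex, and so does Kotschick's inequality $\chi>3|\sigma|$ for Einstein surface bundles \cite{Kot98}. As far as we know, the closed negative Einstein $4$-manifolds constructed so far are locally K\"ahler, or real-hyperbolic, or obtained from real-hyperbolic ones by Dehn filling \cite{And06, Bam12} or by branched covering \cite{FP20, HJ24}. Those of real-hyperbolic origin have zero signature.

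The Einstein constant of a unit-volume metric is locally constant on the Einstein moduli space \cite[Chapter~12]{Bes87}. In higher dimensions it can take many values on one manifold \cite{WZ90}, and even both signs \cite{CL97}. In dimension four, all negative K\"ahler--Einstein metrics on an oriented manifold have the same constant, since $c_1^2=2\chi+3\sigma$. We know of no earlier closed $4$-manifold with two different negative Einstein constants. Recall also that a metric of constant negative scalar curvature is a Yamabe minimizer in its conformal class. The Yamabe invariant of $M$ is therefore at least $-4\Vol(g_k)^{1/2}$, and none of $g_1,\dots,g_{k-1}$ realizes it. In the terminology of \cite{LeB99}, these Einstein metrics are not \emph{supreme}.

The construction uses the fact that the square $X=\Sigma\times\Sigma$ of a hyperbolic surface is K\"ahler--Einstein for two complex structures, $J_+=(J,J)$ and $J_-=(J,-J)$, which induce opposite orientations. The diagonal $D_+$ is $J_+$-holomorphic. If $\cC$ is a set of orientation-reversing isometries of $\Sigma$, the union $D_-$ of their graphs is $J_-$-holomorphic. Suppose that all these surfaces are disjoint, and let $\cO$ be the orbifold with underlying space $X$ and isotropy of order two along $D_+\cup D_-$. Set
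\begin{equation}\label{EV}
\ell=\min_{x\in\Sigma,\ \tau\in\cC}d(x,\tau x),\qquad V=4\pi^2\chi(\Sigma)^2+\tfrac72\pi^2\,(1+|\cC|)\,|\chi(\Sigma)|.
\end{equation}
In Section~\ref{Ssurfaces} we construct, for infinitely many primes $p$, a surface $\Sigma$ with a large group of isometries $G$, and $k$ choices of $\cC$. These choices give diffeomorphic orbifolds, but very different values of $\ell$. Our analytic result is the following.

\begin{theorem}\label{Tgluing}
For the data of Proposition~\ref{Psurfaces}, and for all large $p$, the orbifold $\cO$ carries a $G$-invariant metric $g$ with $\Ric(g)=-g$. Its volume satisfies
\[
c\,e^{-C\ell}\le\frac{\Vol(g)-V}{|G|}\le C\,e^{-\ell/2},
\]
where $c,C>0$ do not depend on $p$.
\end{theorem}

The branched covers we use are variants of those of Atiyah and Kodaira \cite{Ati69, Kod67}. The strategy of producing Einstein metrics on branched covers with wide tubes around the branch locus is due to Fine and Premoselli \cite{FP20}; see \cite{GH25} for a K\"ahler counterpart. Combining K\"ahler pieces of opposite orientations was suggested by Page for Eguchi--Hanson metrics. There, Brendle and Kapouleas \cite{BK17} showed that the interaction between opposite pieces obstructs the gluing. In our setting, symmetry removes the obstructions, and the interaction appears in the volume instead. We do not decide whether the particular manifolds of \cite{DG23} admit Einstein metrics.

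\subsection*{Conventions}
The integer $k$ is fixed throughout. The letters $c$ and $C$ denote positive constants that may change from line to line and do not depend on $p$. All statements are for $p$ sufficiently large. The Laplacian $\Delta$ on functions is non-positive.

\section{Symmetric surfaces with orientation-reversing isometries}\label{Ssurfaces}

In this section, we construct the surfaces. We write $\lambda_1$ for the first positive eigenvalue of $-\Delta$.

\begin{proposition}\label{Psurfaces}
There exist a cocompact Fuchsian triangle group $\Lambda^+$, a torsion-free subgroup $\Gamma_0^+$ of finite index, and infinitely many primes $p$ for which the following holds, with $L=\log p$. There are a closed surface $\Sigma=\IH^2/\Gamma$, where $\Gamma\subset\Gamma_0^+$ is normal in $\Lambda^+$, a finite group $A$ of isometries of $\Sigma$ normalized by $G=\Lambda^+/\Gamma$, and $G$-conjugacy classes $\cC_1,\dots,\cC_k\subset A$ of orientation-reversing isometries, such that:
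\begin{enumerate}
\item $A$ acts freely, and the systole of $\Sigma/A$ is at least $cL$;
\item $|G|\le e^{CL}$ and $\lambda_1(\Sigma)\ge L^{-C}$;
\item $\Gamma_0^+/\Gamma$ centralizes $A$, and $|\cC_j|\ge2$ for each $j$;
\item the numbers $\ell_j$ associated with $\cC_j$ by \eqref{EV} satisfy $\ell_1\ge cL^2$ and $\ell_{j+1}\ge cL^2\ell_j$;
\item any two of the sets $\cC_j$ are conjugate by a diffeomorphism of $\Sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Lambda\subset\operatorname{Isom}(\IH^2)=\PGL_2(\IR)\subset\PSL_2(\IC)$ be the reflection group of a compact hyperbolic Coxeter triangle. A superscript $+$ denotes the orientation-preserving subgroup. After conjugation, the preimage of $\Lambda$ in $\SL_2(\IC)$ has entries in a number field $K$. Almost every prime $p$ that splits completely in $K$ gives a reduction homomorphism $\varphi_p\colon\Lambda\to\PSL_2(\IF_p)$.

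Non-trivial elements of $\ker\varphi_p$ have word length at least $cL$, by an argument of Margulis. Indeed, if a word of length $n$ gives a matrix $B\neq\pm I$ that reduces to $\pm I$, then clearing denominators in an entry of $B\mp I$ gives a non-zero algebraic integer whose norm is divisible by $p$ and is at most $e^{Cn}$ in absolute value. By Dickson's classification, proper subgroups of $\PSL_2(\IF_p)$ are metabelian or have order at most $60$. Hence any fixed finite-index subgroup of $\Lambda$ surjects onto $\PSL_2(\IF_p)$ for large $p$.

Fix one large prime $p_0$ and put $\Gamma_0=\ker\varphi_{p_0}$. This group is torsion-free, and $\Lambda=\Lambda^+\Gamma_0$. Write $H_1(\Gamma_0;\IZ)/\text{torsion}=\IZ^d$, where $d\ge2$, and let $[\gamma]\in\IZ^d$ be the class of $\gamma\in\Gamma_0$. For large $p$, set
\[
\Pi=\Gamma_0\cap\ker\varphi_p,\qquad N=\IH^2/\Pi.
\]
Since $\Pi$ is normal in $\Lambda$, the systole of $N$ is at least $cL$. Since $\Gamma_0^+$ surjects onto $\PSL_2(\IF_p)$, the surface $N$ is non-orientable.

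By Helfgott's theorem \cite{Hel08}, every Cayley graph of $\PSL_2(\IF_p)$ has diameter at most $CL^b$, where $b$ is an absolute constant. So $\Pi$ is generated by words of length at most $CL^b$ in fixed generators of $\Gamma_0$. Among these words, some $\gamma'$ reverses orientation, and some $\gamma''$ has $[\gamma'']\ne0$. One of $\gamma'$, $\gamma''$, $\gamma'\gamma''$ has both properties. Call it $\gamma$.

Choose odd integers $a_1,\dots,a_k$ and a prime $m$ with
\[
L^{j(b+2)}\le a_j\le 2L^{j(b+2)},\qquad L^{(k+1)(b+2)}\le m\le 2L^{(k+1)(b+2)}.
\]
Let $\alpha\colon\Pi\to\IF_m^d$ be the reduction of $[\,\cdot\,]$ modulo $m$, and put $\Gamma=(\ker\alpha)^+$. This subgroup is normal in $\Lambda$. Let $\Sigma=\IH^2/\Gamma$ and
\[
A=\Pi/\Gamma\cong\alpha(\Pi)\times\IZ/2\IZ,
\]
and let $\cC_j$ be the $G$-conjugacy class of the image of $\gamma^{a_j}$. Since $\Sigma/A=N$, property (1) holds.

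We have $|G|\le Cp^3m^d$. The group $A$ is Abelian of exponent $2m$, and it is generated by at most $d+1$ of the short generators of $\Pi$. So the Cayley graph of $\Gamma_0/\Gamma$ has diameter at most $CmL^b$. The spectral gap of a Cayley graph of bounded degree is at least $c/\mathrm{diam}^2$ \cite{DS93}. For regular covers of the fixed surface $\IH^2/\Gamma_0$, this gap is comparable to $\lambda_1$ \cite{Man05}. This proves (2).

Conjugation by $\Gamma_0$ preserves $\alpha$, which gives the first half of (3). Note that
\begin{equation}\label{Esmall}
a_j\le\big|a_j[\gamma]\big|_\infty<m/2 .
\end{equation}
If $\cC_j$ had only one element, then $a_j\alpha(\gamma)$ would be a non-zero element of $H_1(\Gamma_0;\IF_m)$ fixed by $\Lambda^+\Gamma_0=\Lambda$. As $m$ does not divide $[\Lambda:\Gamma_0]$, the fixed subspace is isomorphic to $H_1(\Lambda;\IF_m)$. This group vanishes, because $\Lambda$ is generated by involutions. So (3) holds.

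If $\beta\in\Pi$ has the same image in $A$ as $\gamma^{a_j}$, then $[\beta]\equiv a_j[\gamma]\pmod m$, and \eqref{Esmall} gives $|[\beta]|_\infty\ge a_j$. The translation length of $\beta$ is at least $c|[\beta]|_\infty$. Therefore $ca_j\le\ell_j\le Ca_jL^b$, which proves (4).

Finally, write $H_1(N;\IZ)=\IZ^n\oplus\IZ/2\IZ$, where $n>d$. By a theorem of McCarthy and Pinkall, see \cite{GP05}, every automorphism of $H_1(N;\IZ)$ preserving the mod $2$ intersection pairing is induced by a diffeomorphism. This applies to the level $2$ subgroup of $\SL_n(\IZ)$. That subgroup surjects onto $\SL_n(\IF_m)$, which acts transitively on the surjections $\IF_m^n\to\alpha(\Pi)$. Hence there is a diffeomorphism $f_j$ of $N$ with $\alpha\circ (f_j)_*=a_j\alpha$. It preserves the orientation character, so it lifts to $\Sigma$, and the lift conjugates each $\tau\in A$ to $\tau^{a_j}$. It thus conjugates the $G$-conjugacy class of the image of $\gamma$ to $\cC_j$. This proves (5).
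\end{proof}

\section{Topology of the branched covers}\label{Stopology}

Let $\cC$ be one of the $\cC_j$, and let $X$, $D_\pm$, and $\cO$ be as in the introduction. The graphs that make up $D=D_+\cup D_-$ are disjoint, since $A$ acts freely. Orbifold charts along $D_\pm$ are obtained by taking the square root of a local $J_\pm$-holomorphic equation of $D_\pm$.

Let $\Sigma'\to\Sigma$ be the mod $2$ homology cover. It induces the zero map on mod $2$ cohomology in positive degrees. By the K\"unneth formula, the preimage $D'$ of $D$ in $\Sigma'\times\Sigma'$ is null-homologous modulo $2$. So there is a double cover
\[
M\longrightarrow\Sigma'\times\Sigma'
\]
branched along $D'$. The closed manifold $M$ is a finite orbifold cover of $\cO$.

\begin{proposition}\label{Ptopology}
The manifold $M$ satisfies (1) and (2) of Theorem~\ref{Tmain}.
\end{proposition}

\begin{proof}
Both projections $D'\to\Sigma'$ are coverings, so both projections $M\to\Sigma'$ are surface bundles. Their bases and fibres have genus at least two. Hence $M$ is aspherical, and it is symplectic by Thurston's construction \cite{Thu76}. The diagonal has self-intersection $\chi(\Sigma)$, and each component of $D_-$ has self-intersection $-\chi(\Sigma)$. So
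\[
\sigma(M)=-\tfrac12D'\cdot D'=-\tfrac12\deg(\Sigma'/\Sigma)^2\,(1-|\cC|)\,\chi(\Sigma)\ne0 .
\]

Let $M'$ be a connected finite cover of $M$. The two projections induce bundles $f_i\colon M'\to B_i$ with connected fibres $F_i$, where $B_i$ is a finite cover of $\Sigma$. Let $r_\pm>0$ be the number of points of $F_2$ lying over $D_\pm$. These are the ramification points of $f_1\colon F_2\to B_1$. If $n$ is the degree of this map, then
\begin{equation}\label{ERH}
n\chi(B_1)-\chi(F_2)=r_++r_- .
\end{equation}
Let $e$ be the Euler class of the vertical tangent bundle of $f_1$. Along $F_2$, the differential of $f_2$ maps this bundle to a trivial line bundle, and it vanishes exactly at the ramification points. Near the graph of an isometry $\tau$, the cover is given by $\xi^2=y-\tau(x)$, and this differential is multiplication by $2\xi$. On $F_2$, where $y$ is constant, $\xi$ is a positively oriented coordinate if and only if $\tau$ preserves orientation. Hence
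\begin{equation}\label{Eeuler}
|e\cdot F_2|=|r_+-r_-| .
\end{equation}

Suppose that a compact complex surface $S$ is homotopy equivalent to $M'$. If the fundamental group of an aspherical compact complex surface is an extension of a hyperbolic surface group by another, then the extension is induced by a holomorphic submersion onto a curve \cite{Kot99}, see also \cite{Hil00}. We get holomorphic submersions $f_i'\colon S\to B_i'$, with fibres $F_i'$, that induce the same extensions as the $f_i$. Surface bundles with hyperbolic fibres are determined by these extensions \cite{EE69}. So the homotopy equivalence takes $e$ to $\pm c_1(T_{S/B_1'})$. By asphericity, it takes $[F_2]$ to $\pm[F_2']$. The adjunction formula on $S$ gives
\[
c_1(T_{S/B_1'})\cdot F_2'=c_1(S)\cdot F_2'-n\chi(B_1)=\chi(F_2)-n\chi(B_1).
\]
With \eqref{ERH} and \eqref{Eeuler}, this says that $|r_+-r_-|=r_++r_-$, a contradiction.
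\end{proof}

\section{K\"ahler--Einstein metrics with opposite orientations}\label{SKE}

Let $X_\pm$ be the orbifold obtained from $X$ by imposing isotropy of order two along $D_\pm$ only. It is a complex orbifold for $J_\pm$. In this section, we estimate its K\"ahler--Einstein metric. We start with some notation.

Let $g_0=g'+g''$ be the product of the metrics of curvature $-1$, on $X$ or on $\IH^2\times\IH^2$. Write $\Delta=\Delta_1+\Delta_2$ for its Laplacian, and put
\[
\cL=\Delta-2,\qquad h_\pm(u)=\tfrac12\big(\nabla^2u+J_\pm^*\nabla^2u\big).
\]
If $\omega_0$ is the K\"ahler form of $(g_0,J_\pm)$, then $\omega_0+i\partial\db u$ is the K\"ahler form of $g_0+h_\pm(u)$. The Ricci tensor of this metric is $-g_0-h_\pm(\log\det)$, where $\det=(\omega_0+i\partial\db u)^2/\omega_0^2$. So the metric satisfies $\Ric=-g$ whenever
\begin{equation}\label{EMA}
(\omega_0+i\partial\db u)^2=e^u\omega_0^2 .
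\end{equation}
The linearization of \eqref{EMA} at $u=0$ is $\cL u=0$.

The group $G$ acts diagonally on $X$, preserving $J_\pm$ and $D_\pm$. \emph{From now on, all functions and tensors on $X$ are $G$-invariant, and all integrals over $X$ are divided by $|G|$.} The symbol $\Vol$ keeps its usual meaning. The quotient $X/G$ covers the fixed orbifold $(\IH^2/\Lambda^+)^2$. So, with this normalization, the orbit of a unit ball has measure between $c$ and $C$, and the $L^2$-norm of a tensor controls its $L^2$-norm on every unit ball. The total measure of $X$ is at most $C|G|$.

Let $\rho(x,y)=d(x,y)$ on $\IH^2\times\IH^2$. On $X$, let
\[
\rho_+(x,y)=d(x,y),\qquad\rho_-(x,y)=\min_{\tau\in\cC}d(\tau x,y).
\]
Then $\rho_++\rho_-\ge\ell$. Let $R\ge cL$ be a quarter of the systole of $\Sigma/A$. The sets $\{\rho_\pm\le R\}$ are disjoint tubular neighbourhoods of $D_\pm$, which we call the \emph{tubes}. By Proposition~\ref{Psurfaces}(3), the quotient of either tube by $G$ is isometric to
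\begin{equation}\label{Etube}
\{\rho\le R\}\subset(\IH^2\times\IH^2)/\Lambda',\qquad\Gamma_0^+\subset\Lambda'\subset\Lambda^+,
\end{equation}
where $\Lambda'$ acts diagonally. For $D_-$ the isometry is induced by $\mathrm{id}\times\tau^{-1}$, and it takes $J_-$ to $J_+$. On $\{\rho\ge1\}$, the derivatives of $\rho$ of each positive order are bounded. Moreover $|\nabla\rho|^2=2$, and on functions of $\rho$ we have
\begin{equation}\label{Eradial}
\Delta_1=\Delta_2=\cD,\qquad\text{where }\cD=\partial_\rho^2+\coth\rho\,\partial_\rho .
\end{equation}
Finally, fix a smooth non-decreasing function $\eta$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$.

Let $\widetilde Y$ be the double cover of $\IH^2\times\IH^2$ branched along the diagonal. In coordinates $z_1,z_2$ on the bidisc, it is the complex manifold $\xi^2=z_1-z_2$.

\begin{lemma}\label{Lreference}
There is a smooth function $u_0(\rho)$ on $\{\rho>0\}$, vanishing for $\rho\ge3$, such that $g_0+h_+(u_0)$ extends to a smooth K\"ahler metric on $\widetilde Y$, and $e^{u_0}\omega_0^2$ extends to a smooth positive volume form on $\widetilde Y$.
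\end{lemma}

\begin{proof}
Put $t=\cosh(\rho/2)$ and $T=\sinh(\rho/2)$. For $u=u(\rho)$, the eigenvalues of $g_0+h_+(u)$ relative to $g_0$ are $1+\frac12u'\tanh(\rho/2)$ and $1+u''+\frac12u'\coth(\rho/2)$. They can be written as
\[
\frac{q}{t}\quad\text{and}\quad\frac{dq}{dt},\qquad\text{where }q=t+\frac{t^2-1}{4}\,\frac{du}{dt}.
\]
For $u=T-\log T$ we get $q=(3+T)t/4$. Choose a function $q$ with positive derivative that agrees with this one near $t=1$, and with $t$ for $t\ge2$. Let $u_0$ be the corresponding potential that vanishes for $t\ge 2$. Then $g_0+h_+(u_0)$ is positive away from the diagonal.

Near the diagonal, $u_0=T-\log T+\text{const}$, and
\[
T=|\xi|^2(1-|z_1|^2)^{-1/2}(1-|z_2|^2)^{-1/2}.
\]
So $\omega_0+i\partial\db u_0=\frac34\omega_0+i\partial\db T$, which is smooth and positive along $\xi=0$. The pull-back of $\omega_0^2$ is $|\xi|^2$ times a smooth volume form, which gives the last claim.
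\end{proof}

We use the following form of the Aubin--Yau theorem.

\begin{theorem}[Cheng--Yau {\cite[Section~4]{CY80}}]\label{TCY}
Let $\omega$ be a complete K\"ahler metric of bounded geometry on a complex surface, and let $F$ be a function that is bounded together with its derivatives of each order. There is a unique function $w$, bounded together with its derivatives of each order, such that $\omega+i\partial\db w$ is uniformly equivalent to $\omega$ and
\[
(\omega+i\partial\db w)^2=e^{w+F}\omega^2 .
\]
The bounds in the conclusion depend only on the bounds in the hypotheses.
\end{theorem}

Apply the theorem on $\widetilde Y$, with $\omega=\omega_0+i\partial\db u_0$ and $e^F\omega^2=e^{u_0}\omega_0^2$. By uniqueness, the solution is invariant under all lifts of the diagonal action of $\PSL_2(\IR)$. We get a solution $U=u_0+w$ of \eqref{EMA} that depends only on $\rho$, and a complete K\"ahler--Einstein metric on $\widetilde Y$, the \emph{model metric}
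\[
g_\infty=g_0+h_+(U).
\]
Next, apply the theorem on $X_\pm$, starting from the potential $u_0(\rho_\pm)$. To do so, we work on a regular manifold cover, which exists as in Section~\ref{Stopology}, and descend by uniqueness. We get $G$-invariant solutions $u_\pm=u_0(\rho_\pm)+w_\pm$ of \eqref{EMA} on $X\setminus D_\pm$, and K\"ahler--Einstein orbifold metrics
\[
g_\pm=g_0+h_\pm(u_\pm).
\]
The bounds on $w_\pm$ do not depend on $p$. By the Arzel\`a--Ascoli theorem and uniqueness on $\widetilde Y$, we have $w_\pm\to w$ smoothly on every fixed neighbourhood $\{\rho_\pm\le r\}$ as $p\to\infty$.

The volume of $g_\pm$ is $2\pi^2(K+\frac12D_\pm)^2$, where $K$ is the canonical class of $(X,J_\pm)$. In the complex orientation, each component of $D_\pm$ has square $-|\chi(\Sigma)|$ and canonical degree $2|\chi(\Sigma)|$. Hence the number $V$ of \eqref{EV} is
\begin{equation}\label{EVsum}
V=\Vol(g_+)+\Vol(g_-)-\Vol(g_0).
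\end{equation}

\begin{lemma}\label{Lu}
The functions $u_\pm$ are positive. On $\{\rho_\pm\ge1\}$ they satisfy $|\nabla^ju_\pm|\le C_ju_\pm$ for each $j$, and $|\cL u_\pm|\le Cu_\pm^2$. The same holds for $U$. Moreover, $U$ is non-increasing and tends to $0$ at infinity, and $\sup_{\{\rho_\pm\ge r\}}u_\pm\to U(r)$ as $p\to\infty$, for each $r>0$.
\end{lemma}

\begin{proof}
We drop the signs. Since $u\to+\infty$ along the branch locus, $u$ attains its minimum, and there $e^u\ge1$ by \eqref{EMA}. We can write \eqref{EMA} as
\[
u=\frac12\int_0^1\tr_{g_0+sh(u)}h(u)\,ds .
\]
This is a linear elliptic equation $a^{ij}\nabla_i\nabla_ju=u$. On $\{\rho\ge\frac12\}$, its ellipticity constants and the derivatives of its coefficients are bounded independently of $p$. The strong maximum principle gives $u>0$. The Harnack inequality and the Schauder estimates give $|\nabla^ju|\le C_ju$. Then $|\cL u|\le C|h(u)|^2\le Cu^2$, by \eqref{EMA}. The limit $U$ is non-negative and non-zero, so the same arguments apply to it.

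By \eqref{EMA}, $u$ has no positive local maximum. So its supremum on $\{\rho\ge r\}$ is attained on $\{\rho=r\}$, and it converges to $U(r)$. In particular $U$ is non-increasing. Since its higher derivatives are bounded, $U'$ and $U''$ tend to $0$. Hence $h_+(U)\to0$, and then $U\to0$ by \eqref{EMA}.
\end{proof}

To estimate the product $u_+u_-$, we compare with solutions of a linear equation. Define $f_\pm$, $v_\pm$, and $W$ on $X$ by
\[
f_\pm=1-\eta(\rho_\pm-1),\qquad-\cL v_\pm=f_\pm,\qquad W=\int_Xv_+f_-=\int_Xv_-f_+ .
\]
The number $W$ measures the interaction between $D_+$ and $D_-$.

\begin{lemma}\label{Lv}
The following estimates hold.
\begin{enumerate}
\item $ce^{-C\rho_\pm}\le v_\pm\le Ce^{-\rho_\pm/2}$ on $X$, and $\int_{\{\rho_\pm\ge r\}}v_\pm\le Ce^{-cr}$ for $r\le R$.
\item $cW\le v_\pm\le CW$ on $\{\rho_\mp\le2\}$, and $ce^{-C\ell}\le W\le Ce^{-\ell/2}$.
\item $v_+v_-\le CW$ on $X$.
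\item $cv_\pm\le u_\pm\le Cv_\pm$ on $\{\rho_\pm\ge1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We again drop the signs where possible. By the maximum principle, $0<v\le\frac12$ on $X$, and $v\ge c$ on $\{\rho\le6\}$. Together with the Harnack inequality on $\{\rho>2\}$, this gives
\begin{equation}\label{EHarnack}
v(a)\le Cv(a')\qquad\text{whenever }d(a,a')\le1 .
\end{equation}

(1) The lower bound follows from \eqref{EHarnack}. With $\phi=\rho/2$, integration by parts gives
\[
\int|\nabla(e^\phi v)|^2+(2-|\nabla\phi|^2)e^{2\phi}v^2=\int e^{2\phi}fv\le C .
\]
As $|\nabla\phi|^2\le\frac12$, the upper bound follows from \eqref{EHarnack}. Now let $m(r)=\int_{\{\rho\ge r\}}v$. Then $m(0)=\frac12\int f\le C$, and for $2\le r\le R-1$ we have
\[
2m(r+1)\le\int\eta(\rho-r)\,\Delta v=\int v\,\Delta\eta(\rho-r)\le C\big(m(r)-m(r+1)\big).
\]
So $m(r)$ decays exponentially in this range.

(2) By \eqref{Etube}, the set $\{\rho_\mp\le2\}/G$ has bounded diameter, and $c\le\int f_\mp\le C$. So the first claim follows from \eqref{EHarnack}. The second follows from (1), since the minimum of $\rho_+$ on $D_-$ is $\ell$.

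(3) Given $a\in X$, choose an invariant function $0\le f_a\le1$ supported in the unit neighbourhood of the orbit $Ga$, with $\int f_a\ge c$. Solve $-\cL v_a=f_a$. Then $v_a\le\frac12$, so $v_+\ge c\,v_+(a)\,v_a$ on the support of $f_a$, by \eqref{EHarnack}. By the maximum principle, this inequality holds on all of $X$. Therefore
\[
W\ge c\,v_+(a)\int v_af_-=c\,v_+(a)\int f_av_-\ge c\,v_+(a)\,v_-(a).
\]

(4) Let $|\cL u|\le C_*u^2$, as in Lemma~\ref{Lu}. By that lemma, we can fix $r_1\ge2$ such that $C_*u\le\frac12$ on $\{\rho\ge r_1\}$. On this set,
\[
\cL(u^2)=2u^2+2u\cL u+2|\nabla u|^2\ge u^2,
\]
and hence $\cL(u+C_*u^2)\ge0\ge\cL(u-C_*u^2)$. On $\{1\le\rho\le r_1\}$, both $u$ and $v$ lie between positive constants. Since $\cL v=0$ on $\{\rho\ge r_1\}$, the maximum principle gives $u+C_*u^2\le Cv$ and $u-C_*u^2\ge cv$ there.
\end{proof}

Since $\ell\ge cL^2$, part (2) shows that
\begin{equation}\label{Etiny}
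e^{C'L}\,W\longrightarrow0\quad\text{as }p\to\infty,\qquad\text{for every fixed }C'.
\end{equation}

\section{Einstein metrics on the branched covers}\label{Sgluing}

In this section, we prove the existence statement of Theorem~\ref{Tgluing}. For a metric $g$, consider the Einstein operator on symmetric $2$-tensors, and its quadratic form:
\[
E_g=\nabla^*\nabla-2\mathring R,\qquad Q_g(h)=\int\langle E_gh,h\rangle .
\]
The sign convention is $\mathring Rg=\Ric$. If two metrics of bounded curvature are $\varepsilon$-close in $C^2$ on the support of $h$, with $\varepsilon$ small, then
\begin{equation}\label{Eperturb}
Q_g(h)\ge(1-C\varepsilon)\,Q_{\tilde g}(h)-C\varepsilon\|h\|_{L^2}^2 .
\end{equation}

Let $Y_0=(\IH^2\times\IH^2)/\Gamma_0^+$. The diagonal projects to a compact curve $D_0\subset Y_0$, whose normal bundle is its tangent bundle. Let $Y$ be the orbifold obtained by imposing isotropy of order two along $D_0$. The metric $g_\infty$ descends to $Y$. We first bound the Einstein operators of the product metric and of the model metric.

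\begin{lemma}\label{Lproduct}
We have $E_{g_0}\ge\frac14$ on $L^2(Y_0)$, and $E_{g_0}\ge L^{-C}$ on $G$-invariant tensors on $X$.
\end{lemma}

\begin{proof}
The operator preserves the splitting
\[
S^2T^*=\IR g'\oplus\IR g''\oplus(T_1^*\otimes T_2^*)\oplus S_0^2T_1^*\oplus S_0^2T_2^* .
\]
It equals $\nabla^*\nabla+2$ on the first two summands and $\nabla^*\nabla$ on the third. By Bochner's formula, $\nabla^*\nabla\ge1$ on $1$-forms on a hyperbolic surface. So $E_{g_0}\ge2$ on these three summands.

On $S_0^2T_1^*$ we have $E_{g_0}=(\nabla_1^*\nabla_1-2)-\Delta_2$. On a hyperbolic surface, the operator $\nabla^*\nabla-2$ on trace-free tensors is a positive multiple of $\db^*\db$ on quadratic differentials. In particular it is non-negative. In $Y_0$, the fibres of both projections are copies of $\IH^2$, so $-\Delta_2\ge\frac14$.

On $X$, write $h=\bar h+h'$, where $\bar h$ is the average of $h$ in the second variable. The operator preserves this splitting, and it is at least $\lambda_1(\Sigma)\ge L^{-C}$ on $h'$. The tensor $\bar h$ is $G$-invariant on $\Sigma$, so it descends to the fixed orbifold $\IH^2/\Lambda^+$. A triangle orbifold has no non-zero holomorphic quadratic differentials, so the operator is at least $c$ on $\bar h$. The last summand is treated in the same way.
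\end{proof}

\begin{lemma}\label{Lmodel}
There is $\mu>0$ such that $E_{g_\infty}\ge2\mu$ on $L^2(Y)$.
\end{lemma}

\begin{proof}
We use Koiso's formulas for a K\"ahler metric with $\Ric=-g$; see \cite{Koi83} and \cite[12.92--12.93]{Bes87}. The Einstein operator preserves the splitting into Hermitian and anti-Hermitian tensors. On the former, viewed as $(1,1)$-forms, it is the Hodge Laplacian plus $2$. On the latter, viewed as $(0,1)$-forms with values in the holomorphic tangent bundle, it is a positive multiple of the Kodaira Laplacian $\Box$. So $E_{g_\infty}\ge0$.

By Lemma~\ref{Lu}, the difference $g_\infty-g_0$ tends to $0$ in $C^2$ at infinity. By \eqref{Eperturb} and Lemma~\ref{Lproduct}, we have $E_{g_\infty}\ge\frac18$ outside a compact set, so the spectrum below $\frac18$ is discrete. It remains to show that a harmonic $L^2$ form $\varphi\in\Omega^{0,1}(Y,TY)$ vanishes. Such a form is $\db$-closed and $\db^*$-closed, by completeness.

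First note that $\Box\ge c$ on $L^2\Omega^{0,1}(Y_0,TY_0)$ for the metric $g_0$. Indeed, $\Box$ is the sum of the non-negative Kodaira Laplacians of the two factors. On $\Lambda_j^{0,1}\otimes T_i$ with $i=j$, one of them is the Laplacian on functions on $\IH^2$. For $i\ne j$, one of them is the Laplacian on sections of the negatively curved line bundle $T\IH^2$. Both are bounded below by a positive constant.

Cover $D_0$ by finitely many coordinate bidiscs. On each of them write $\varphi=\db Z_i$, where $Z_i$ is a smooth orbifold vector field. The differences $Z_i-Z_j$ are holomorphic orbifold vector fields. These are the same as holomorphic vector fields on $Y_0$ tangent to $D_0$: if $\zeta=\xi^2$ is an equation of $D_0$, then $\xi\partial_\xi=2\zeta\partial_\zeta$. Choose smooth functions $\psi_i$ on $Y_0$, compactly supported in the bidiscs, whose sum is $1$ near $D_0$. Put $\varphi'=\varphi-\db\sum_i\psi_iZ_i$. Near $D_0$, in the $j$th bidisc,
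\[
\varphi'=\sum_i\db\psi_i\otimes(Z_j-Z_i).
\]
So $\varphi'$ is a smooth $\db$-closed $L^2$ form on $Y_0$, and its values along $D_0$ are tangent to $D_0$. By the previous paragraph, $\varphi'=\db Z$ for a smooth $L^2$ vector field $Z$ on $Y_0$. The normal component of $Z|_{D_0}$ is then a holomorphic section of a line bundle of negative degree, so it vanishes.

Thus $Z^\zeta=O(|\zeta|)$. In an orbifold chart, the component $Z^\xi=Z^\zeta/2\xi$ is $O(|\xi|)$ and has bounded first derivatives. So $Z$ is a locally Lipschitz $L^2$ vector field on $Y$, and $\varphi=\db(Z+\sum_i\psi_iZ_i)$. Since $\db^*\varphi=0$ and $Y$ is complete, $\varphi=0$.
\end{proof}

We now superpose $g_+$ and $g_-$. Let $r$ be a large number, independent of $p$, to be fixed in Section~\ref{Svolume}. How large $p$ must be may depend on $r$. Constants that depend on $r$ carry the subscript $r$. Put $\eta_\pm=\eta(\rho_\pm-r)$ and
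\[
g^\sharp=g_0+h_+(\eta_-u_+)+h_-(\eta_+u_-).
\]
This tensor equals $g_\pm$ on $\{\rho_\pm\le r\}$. Elsewhere it is $Ce^{-r/2}$-close to $g_0$, by Lemmas~\ref{Lu} and~\ref{Lv}. So it is a smooth $G$-invariant metric on $\cO$, with geometry bounded independently of $p$.

\begin{lemma}\label{Lapprox}
We have $\|\Ric(g^\sharp)+g^\sharp\|_{C^1}\le C_rW$. Moreover, $E_{g^\sharp}\ge L^{-C}$ on $G$-invariant tensors.
\end{lemma}

\begin{proof}
On $\{\rho_\pm\le r+1\}$, the metric $g^\sharp$ differs from the Einstein metric $g_\pm$ by at most $C_rW$ in $C^3$. This follows from Lemma~\ref{Lu}, Lemma~\ref{Lv}(2) and (4), and \eqref{EHarnack}. On the rest of $\cO$ we have $g^\sharp=g_0+h_+(u_+)+h_-(u_-)$. The tensor $\Ric(g)+g$ is a smooth function of the $2$-jet of $g$, and it vanishes for $g_0$, $g_+$, and $g_-$. So for $g^\sharp$ this tensor and its first derivative are bounded there by $Cu_+u_-$, which is at most $CW$ by Lemma~\ref{Lv}.

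Write $Q=Q_{g^\sharp}$. On each tube, $g^\sharp-g_\infty$ tends to $0$ uniformly in $C^2$ as $p\to\infty$. Indeed, this holds on every fixed neighbourhood of $D_\pm$, and far from $D_\pm$ both metrics are close to $g_0$. By \eqref{Etube}, \eqref{Eperturb}, and Lemma~\ref{Lmodel},
\begin{equation}\label{Etubegap}
Q(h)\ge\mu\|h\|_{L^2}^2\qquad\text{for $h$ supported in the tubes.}
\end{equation}

Let $h$ be an invariant eigentensor of $L^2$-norm $1$, with the lowest eigenvalue $\lambda$. We may assume that $\lambda\le\mu/2$. For every Lipschitz function $f$ we have
\begin{equation}\label{EIMS}
Q(fh)=\lambda\|fh\|_{L^2}^2+\int|\nabla f|^2|h|^2 .
\end{equation}
Take $f=e^{\delta(R-\rho_\pm)}-1$ on the tubes and $f=0$ elsewhere. For a small fixed $\delta>0$, we have $|\nabla f|^2\le\frac\mu4(f^2+1)$. Then \eqref{Etubegap} and \eqref{EIMS} give $\|fh\|_{L^2}\le1$. Hence
\[
\int_{\{\rho_\pm\le R/2+1\}}|h|^2\le Ce^{-\delta R}.
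\]
Now take $f=\eta(\rho_+-R/2)\,\eta(\rho_--R/2)$. Then $\|fh\|_{L^2}\to1$, and \eqref{EIMS} gives
\[
Q(fh)\le\lambda\|fh\|_{L^2}^2+Ce^{-\delta R}.
\]
On the support of $f$, the metric $g^\sharp$ is $Ce^{-R/4}$-close to $g_0$ in $C^2$. By \eqref{Eperturb} and Lemma~\ref{Lproduct}, we obtain $\lambda\ge\frac12L^{-C}-Ce^{-cR}$. Since $R\ge cL$, the last term is negligible.
\end{proof}

\begin{proposition}\label{PEinstein}
There is a smooth $G$-invariant metric $g$ on $\cO$ with $\Ric(g)=-g$ and $\|g-g^\sharp\|_{C^2}\le e^{CL}W$.
\end{proposition}

\begin{proof}
We use the Bianchi gauge, as in \cite{Biq00}. Let $B=\delta+\frac12d\tr$ be the Bianchi operator of $g^\sharp$. For $g=g^\sharp+h$, put
\[
\Phi(h)=\Ric(g)+g+\delta_g^*Bh .
\]
This is a smooth map from a ball of invariant $C^{2,1/2}$ tensors to invariant $C^{0,1/2}$ tensors. The radius of the ball, and a bound for the second derivative of $\Phi$, can be chosen independently of $p$. By Lemma~\ref{Lapprox}, we have $\|\Phi(0)\|\le C_rW$, and $d\Phi_0$ differs from $\frac12E_{g^\sharp}$ by a zeroth-order term of norm at most $C_rW$.

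The Schauder estimates and Lemma~\ref{Lapprox} give
\[
\|h\|_{C^{2,1/2}}\le C\big(\|E_{g^\sharp}h\|_{C^{0,1/2}}+\|h\|_{L^2}\big)\le CL^C|G|^{1/2}\,\|E_{g^\sharp}h\|_{C^{0,1/2}} .
\]
So, by \eqref{Etiny}, the operator $d\Phi_0$ has an inverse of norm at most $e^{CL}$. By \eqref{Etiny} again, $\|d\Phi_0^{-1}\|^2\,\|\Phi(0)\|\to0$. The contraction principle gives a solution of $\Phi(h)=0$ with $\|h\|_{C^{2,1/2}}\le e^{CL}W$. It is smooth by elliptic regularity.

Applying the Bianchi operator of $g$ to the equation $\Phi(h)=0$, we get
\[
\big(\nabla^*\nabla-\Ric(g)\big)Bh=0 .
\]
Since $\Ric(g)$ is close to $-g$, it is negative definite. Hence $Bh=0$, and $g$ is Einstein.
\end{proof}

\section{Volumes of the Einstein metrics}\label{Svolume}

It remains to show that the interaction between $D_+$ and $D_-$ changes the volume.

\begin{proposition}\label{Pvolume}
If $r$ is fixed and sufficiently large, then the metric $g$ of Proposition~\ref{PEinstein} satisfies
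\[
cW\le\frac{\Vol(g)-V}{|G|}\le C_rW .
\]
\end{proposition}

\begin{proof}
Consider the functional $\cS(g)=\int(s_g+2)\,d\mu_g$, where $s_g$ is the scalar curvature. Writing $P=\Ric(g)+g$, its first variation is
\begin{equation}\label{Efirst}
d\cS_g(h)=-\int\big\langle P-\tfrac12(\tr P)g,\,h\big\rangle\,d\mu_g .
\end{equation}
A metric with $P=0$ is a critical point, with critical value $-2\Vol/|G|$.

\smallskip
\emph{Step 1: reduction to a second variation.}
Since $g$ is critical, we have $\cS(g^\sharp)-\cS(g)=O(e^{CL}W^2)$, and this is $o(W)$ by \eqref{Etiny}. In the same way, the metrics $g_\pm^\flat=g_0+h_\pm(\eta_\mp u_\pm)$ on $X_\pm$ satisfy $\cS(g_\pm^\flat)-\cS(g_\pm)=o(W)$. By \eqref{EVsum},
\begin{equation}\label{EI}
\frac{\Vol(g)-V}{|G|}=-\frac I2+o(W),\qquad I=\cS(g^\sharp)-\cS(g_+^\flat)-\cS(g_-^\flat)+\cS(g_0).
\end{equation}
The four integrands in $I$ cancel pointwise on $\{\rho_+\le r\}$ and on $\{\rho_-\le r\}$.Let $\Omega=\{\rho_+\ge r,\ \rho_-\ge r\}$, and put
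\[
\hat u_\pm=\eta(\rho_\pm-r+2)\,\eta_\mp u_\pm,\qquad k_\pm=h_\pm(\hat u_\pm).
\]
These are smooth on $X$, and the $2$-jet of $k_\pm$ is bounded by $Cv_\pm$. The new cut-off functions equal $1$ near $\Omega$, and the cancellation outside $\Omega$ persists. So
\[
I=\cS(g_0+k_++k_-)-\cS(g_0+k_+)-\cS(g_0+k_-)+\cS(g_0).
\]
Apply Taylor's formula to the integrand. By Lemma~\ref{Lv}(1) and (3),
\begin{equation}\label{Ecubic}
\big|I-d^2\cS_{g_0}(k_+,k_-)\big|\le C\int_\Omega v_+v_-(v_++v_-)\le Ce^{-cr}W .
\end{equation}

\smallskip
\emph{Step 2: the second variation.}
By the formula for the Ricci tensor preceding \eqref{EMA}, the derivative of $P$ at $g_0$ in the direction $k_+$ is $-\frac12h_+(\cL\hat u_+)$. For any function $u$,
\[
h_\pm(u)=\tfrac12(\Delta_1u)\,g'+\tfrac12(\Delta_2u)\,g''+(\text{a $J_\pm$-invariant section of }T_1^*\otimes T_2^*).
\]
On $T_1^*\otimes T_2^*$ we have $J_-^*=-J_+^*$. So the mixed parts of $h_+(\cL\hat u_+)$ and $h_-(\hat u_-)$ are orthogonal. Differentiating \eqref{Efirst} and integrating by parts, we get
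\begin{align*}
d^2\cS_{g_0}(k_+,k_-)&=-\frac14\int_X(\Delta_1\cL\hat u_+)(\Delta_2\hat u_-)+(\Delta_2\cL\hat u_+)(\Delta_1\hat u_-)\\
&=-\frac12\int_X(\cL\hat u_+)\,\Delta_1\Delta_2\hat u_- .
\end{align*}
The last integrand is supported in $\Omega$, where $\cL\hat u_+=\eta_-\cL u_++[\Delta,\eta_-]u_+$. As $|\cL u_+|\le Cu_+^2$, the first term contributes at most $Ce^{-cr}W$ in absolute value, as in \eqref{Ecubic}. The second term is supported on $\{r\le\rho_-\le r+1\}$, where $\hat u_-=u_-$. Hence
\begin{equation}\label{EJ}
\Big|\frac{\Vol(g)-V}{|G|\,W}-\frac{H_p}4\Big|\le Ce^{-cr}+o(1),\qquad
H_p=\int_{\{r\le\rho_-\le r+1\}}\Big([\Delta,\eta_-]\frac{u_+}W\Big)\,\Delta_1\Delta_2u_- .
\end{equation}
By Lemmas~\ref{Lu} and~\ref{Lv}, we have $|H_p|\le C_r$. This proves the upper bound.

\smallskip
\emph{Step 3: the main term is positive.}
Let $H$ be any subsequential limit of $H_p$. Pass to a further subsequence on which the group $\Lambda'$ of \eqref{Etube} is constant. On the tube around $D_-$, we have $u_-\to U$. By Lemmas~\ref{Lu} and~\ref{Lv}, we may also assume that $u_+/W$ converges smoothly on compact sets to a positive function $v$ on $(\IH^2\times\IH^2)/\Lambda'$. This function satisfies
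\[
\cL v=0,\qquad|\nabla v|\le Cv,\qquad v\ge c\ \text{ on }\{\rho=0\},\qquad Uv\le C\ \text{ on }\{\rho\ge1\}.
\]

By \eqref{EMA} and \eqref{Eradial}, the function $\cD U-U$ is a smooth function of $\nabla^2U$ that vanishes to second order at $\nabla^2U=0$. Lemma~\ref{Lu} then gives
\[
\Delta_1\Delta_2U=\cD^2U=U+O(U^2).
\]
The error contributes to $H$ at most $C\int_{\{\rho\ge r\}}U^2v\le C\int_{\{\rho\ge r\}}U$. This is at most $Ce^{-cr}$, by Lemma~\ref{Lv}(1) and (4).

Let $\bar v(\rho)$ be the mean of $v$ over the level sets of $\rho$. The volume measure pushes forward under $\rho$ to $\kappa\sinh\rho\,d\rho$, where $\kappa=2\pi\operatorname{area}(\IH^2/\Lambda')\ge c$. Since $|\nabla\rho|^2=2$ and $\Delta\rho=2\coth\rho$, the mean of $\Delta f$ is $2\cD\bar f$ for every smooth function $f$. So $\cD\bar v=\bar v$, and one integration by parts gives
\begin{equation}\label{EWronskian}
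H=2\kappa\int_r^{r+1}\eta'(\rho-r)\,\big(U\bar v'-U'\bar v\big)\sinh\rho\,d\rho+O(e^{-cr}).
\end{equation}

Let $\nu>0$ satisfy $\nu(\nu+1)=1$. The equation $\cD f=f$ is Legendre's equation in the variable $\cosh\rho$. As $\bar v$ is bounded at $0$, we have $\bar v=\bar v(0)P_\nu(\cosh\rho)$, and therefore $\bar v'\ge ce^{\nu\rho}$ for $\rho\ge1$. The second solution $Q_\nu(\cosh\rho)$ is comparable to $e^{-(\nu+1)\rho}$ for $\rho\ge1$. As in the proof of Lemma~\ref{Lv}(4), the function $U-C_*U^2$ is a positive supersolution on $[r_1,\infty)$. The maximum principle gives $U\ge cQ_\nu(\cosh\rho)$ there. Since $U'\le0$, we conclude that
\[
\big(U\bar v'-U'\bar v\big)\sinh\rho\ge U\bar v'\sinh\rho\ge c\qquad\text{for }\rho\ge r_1 .
\]
By \eqref{EWronskian}, $H\ge c-Ce^{-cr}$, with constants that depend neither on $r$ nor on the subsequence. We now fix $r$ so large that this error, and the one in \eqref{EJ}, are small compared with the main term. This proves the lower bound.
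\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tgluing}]
Combine Propositions~\ref{PEinstein} and~\ref{Pvolume} with Lemma~\ref{Lv}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tmain}]
Let $\cO_j$ be the orbifold associated with $\cC_j$. If a diffeomorphism $f$ of $\Sigma$ conjugates $\cC_i$ to $\cC_j$, then $f\times f$ preserves the diagonal and takes the graphs of $\cC_i$ to those of $\cC_j$. By Proposition~\ref{Psurfaces}(5) and uniqueness of tubular neighbourhoods, the orbifolds $\cO_1,\dots,\cO_k$ are diffeomorphic. They also have the same value of $V$.

By Theorem~\ref{Tgluing}, each $\cO_j$ carries a metric with $\Ric=-g$ and volume $V+|G|\varepsilon_j$, where
\[
ce^{-C\ell_j}\le\varepsilon_j\le Ce^{-\ell_j/2}.
\]
Since $\ell_{j+1}\ge cL^2\ell_j$, we have $\varepsilon_1>\dots>\varepsilon_k$ for large $p$. Pull these metrics back to $\cO_1$, and then to its finite cover $M$ from Section~\ref{Stopology}. This gives (3), while (1) and (2) are Proposition~\ref{Ptopology}. Finally, $\chi(M)\ge\chi(\Sigma)^2$ tends to infinity with $p$, so we obtain infinitely many manifolds.
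\end{proof}

\end{document}
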